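\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Global weak solutions for isothermal compressible flow]
{Existence of global weak solutions to the three-dimensional isothermal compressible Navier--Stokes equations and to related models for dilute polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

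\begin{abstract}
We prove the existence of global-in-time weak solutions to the compressible Navier--Stokes equations on the three-dimensional torus, with constant viscosities and pressure $c_p\rho^\gamma$, $1\le\gamma<\frac{17}{16}$. The isothermal case is included. The initial data are smooth, free of vacuum and arbitrarily large. The solutions belong to the energy class, are renormalized, and attain their data strongly. Their energy is nonincreasing and balances any prescribed fraction $\vartheta<1$ of the viscous dissipation. Alternatively, the full energy balance holds up to a prescribed error, which may be arbitrarily small. The central step, valid for every $\gamma\ge1$, shows that a positive semidefinite stress that is arbitrarily small in $L^\infty(0,T;L^1)$ suffices to keep a flow smooth. This stress is then replaced by the momentum flux of small, dense, fast particles of the fluid. We also construct weak solutions when the solvent carries FENE-type bead-spring chains.
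\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of large solutions to the equations of compressible viscous flow in three space dimensions when the adiabatic exponent is equal, or close, to $1$. Barrett and S\"uli \cite{BS} constructed global weak solutions for a dilute solution of finitely extensible nonlinear elastic (FENE) chains in a compressible solvent with $\gamma>\frac32$. Their fluid is kept at constant temperature, yet Boyle's law $\gamma=1$ lies outside their theory. The restriction comes from the solvent, so we begin with the solvent equations and add the polymers in Section \ref{sec:pol}.

Let $\T=\R/\mathbb Z$. Given $T>0$, problem (P) is to find $\rho$ and $u$ on $[0,T]\times\T^3$ such that
\begin{equation}\label{P}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\dv\cT(\rho,u)=0,\qquad (\rho,u)(0)=(\rho_0,u_0),
\end{equation}
where, with $\DD u=\frac12(\nabla u+\nabla u^{\rm T})$,
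\[
\cT(\rho,u)=\rho u\otimes u+p(\rho)I-S(u),\qquad p(\rho)=c_p\rho^\gamma,\qquad
S(u)=\mu^S\big(\DD u-\tfrac13(\dv u)I\big)+\mu^B(\dv u)I .
\]
The constants satisfy $c_p,\mu^S>0$, $\mu^B\ge0$ and $\gamma\ge1$. We assume throughout that
\begin{equation}\label{data}
\rho_0,\,u_0\in C^\infty(\T^3),\qquad \rho_0>0 .
\end{equation}
Put $P(\rho)=p(\rho)/(\gamma-1)$ if $\gamma>1$ and $P(\rho)=c_p(\rho\log\rho-\rho+1)$ if $\gamma=1$. The energy and the dissipation rate are
\[
E=\int\Big[\tfrac12\rho|u|^2+P(\rho)\Big]dx,\qquad \cD(u)=\int S(u):\nabla u\,dx ,
\]
and classical solutions satisfy $E(t)+\int_0^t\cD=E(0)$.

\begin{definition}\label{def}
A weak solution of {\rm(P)} consists of $\rho\ge0$ and $u$ such that $E\in L^\infty(0,T)$, $u\in L^2(0,T;H^1)$, $\rho,\rho u\in C([0,T];L^1)$, the initial conditions hold, and the equations \eqref{P} and
\[
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
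\]
hold in the sense of distributions for all $b\in C^1[0,\infty)$ with $b'$ compactly supported.
\end{definition}

In three dimensions, weak solutions with $E(t)+\int_0^t\cD\le E(0)$ were obtained by Lions \cite{Li} for $\gamma\ge\frac95$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>\frac32$; see also \cite{NS}. For smaller $\gamma$ the energy bound does not exclude concentration of $\rho u\otimes u$, a phenomenon studied by Hu \cite{Hu}. Recently Hong, Peng and Zhu \cite{HPZ} reached $\gamma>\frac43$ on the torus, and Liu and Zhang \cite{LZ} reached $\gamma>\frac98$ on $\R^3$. For the isothermal problem in two dimensions, see Plotnikov and Weigant \cite{PW} and Yu \cite{Yu}. All of these works proceed by compactness. Huang and Zhou \cite{HZ} have used convex integration to construct distributional solutions of \eqref{P} on which no energy inequality is imposed. We know of no published large-data existence theorem in three dimensions with a dissipative energy law when $\gamma\le\frac98$.

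Our main result, Theorem \ref{main}, states that for $1\le\gamma<\frac{17}{16}$, all data \eqref{data} and every $\vartheta\in(0,1)$, problem (P) has a weak solution with
\begin{equation}\label{lawa}
E(t)+\vartheta\int_s^t\cD(u)=E(s)\qquad(0\le s\le t\le T).
\end{equation}
Likewise, for every $\omega\in C[0,T]$ with $\omega(0)=0$ and $\omega>0$ on $(0,T]$, it has a weak solution with
\begin{equation}\label{lawb}
E(t)+\int_0^t\cD(u)=E(0)+\omega(t)\qquad(0\le t\le T).
\end{equation}

\begin{remark}
We do not reach the limiting case $\vartheta=1$, $\omega=0$ for prescribed data. The error $\omega$ may, however, be as small as we please, and may vanish at $t=0$ as fast as we please. It may also be constant after an arbitrarily short time, from which the exact energy identity then holds; see Corollary \ref{dense}. For comparison, the energy inequality in \cite{BS} carries a factor $e^t$ on its right-hand side, which corresponds to $\omega(t)=(e^t-1)E(0)$.
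\end{remark}

The proof rests on the following formal computation. Add a positive semidefinite stress $R$ to $\cT$. Then
\[
\frac{dE}{dt}+\cD(u)=\int R:\DD u\,dx .
\]
Subject to $\int\tr R\le\delta$, the right-hand side can be made equal to $-\delta\Lambda(u)$, where $\Lambda(u)$ is the largest rate of compression of $u$. However small $\delta$ is, this gives $\Lambda(u)\in L^1(0,T)$. On the other hand, a positive semidefinite stress is the momentum flux of a collection of particles with kinetic energy $\frac12\int\tr R$. The argument has four steps.

\emph{Step 1.} In Section \ref{sec:rel} we characterize the forces that a small positive semidefinite stress can exert. We also show that free transport barely increases $\cD$ over times short compared with $1/\Lambda$.

\emph{Step 2.} In Section \ref{sec:sub} we show that the bound on $\int\Lambda(u)$ keeps the flow smooth. This is the main difficulty, because the bound is one-sided and scale-critical, and the density has no uniform lower bound. Comparison with free transport yields a reverse inequality in time, in the spirit of Gehring \cite{Ge}, which closes the estimates.

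\emph{Step 3.} In Section \ref{sec:par} we replace $R$ by the flux of dense particles of the fluid. Only here do we need $\gamma<\frac{17}{16}$.

\emph{Step 4.} In Section \ref{sec:P} we iterate Step 3 while keeping track of the energy.

Steps 3 and 4 follow the convex integration strategy of De Lellis and Sz\'ekelyhidi \cite{DS}. Concentrated building blocks and temporal correctors come from Buckmaster and Vicol \cite{BV}. The use of a single moving block that acts through its time average is due to Bru\`e, Colombo and Kumar \cite{BCK}.

\section{The relaxed problem}\label{sec:rel}

We write $\|\cdot\|_q$ for the norm of $L^q(\T^3)$. Inequalities between symmetric matrices are meant in the sense of quadratic forms. A \emph{pair} is a solution $(\rho,u)\in C^1([0,T];C^\infty(\T^3))$ of the continuity equation with $\rho>0$. Its \emph{residual} is
\[
f=\partial_t(\rho u)+\dv\cT(\rho,u).
\]
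The relaxed problem is to find a pair and a continuous field $R\ge0$ with $f+\dv R=0$.

For a smooth periodic vector field $v$, let
\[
\Lambda(v)=\min\{\lambda\ge0:\ \DD v\ge-\lambda I\text{ on }\T^3\}.
\]
This functional is convex, positively homogeneous and translation invariant. With $\mu=\frac12\mu^S$ and $\nu=\frac23\mu^S+\mu^B>\mu$,
\begin{equation}\label{Dform}
\cD(v)=\nu\|\nabla v\|_2^2-(\nu-\mu)\|\operatorname{curl}v\|_2^2\ge\mu\|\nabla v\|_2^2 .
\end{equation}
Let $\mathcal K_N\ge0$ be the product Fej\'er kernel of degree $N$.

\begin{lemma}\label{osl}
If $v$ is smooth and has mean zero, then
\[
\|v\|_\infty\le C\Lambda(v),\qquad \|v\|_\infty\le C\Lambda(v)^{1/3}\|\nabla v\|_2^{2/3}.
\]
There are $\eps_N\to0$ such that $\|v-\mathcal K_N*v\|_2\le\eps_N\Lambda(v)$ for all smooth $v$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(v)$. For $x,y\in\R^3$ we have $(v(x)-v(y))\cdot(x-y)\ge-\Lambda|x-y|^2$. Take $x,y\in[0,1]^3$ and replace $y$ by $y\pm10e_i$. This gives
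\[
10|v_i(x)-v_i(y)|\le\sqrt3\,|v(x)-v(y)|+C\Lambda,
\]
and hence the first bound.

Let $|v(x_0)|=a=\|v\|_\infty$. The same inequality gives $|v|\ge a/4$ on the cone with vertex $x_0$, axis $v(x_0)$, half-angle $\pi/3$ and radius $ca/\Lambda$. By the first bound, this cone fits into the torus if $c$ is small. Thus $a^6(a/\Lambda)^3\le C\|v\|_6^6\le C\|\nabla v\|_2^6$.

Finally, $\int\dv v=0$ implies $\|\DD v\|_1\le C\Lambda$. Fields of bounded deformation embed compactly in $L^1$ \cite{TS}. The mean-zero fields with $\Lambda\le1$ are therefore precompact in $L^2$, and the last claim follows.
\end{proof}

For $f\in L^2$ with mean zero, put
\[
\cN(f)=\sup\Big\{-\int f\cdot\varphi\,dx:\ \varphi\in C^\infty,\ \Lambda(\varphi)\le1\Big\}.
\]
Then $\cN$ is sublinear and $\cN(f)\le C\|f\|_2$. The next lemma is a form of the duality between monotone maps and positive semidefinite stresses; cf.\ \cite{CW}.

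\begin{lemma}\label{dual}
Let $f\in C([0,T];L^4)$ have mean zero, and let $\cN(f(t))\le\delta$ for all $t$, where $\delta>0$. Then there is a continuous $R\ge0$ with $f+\dv R=0$ and $\int\tr R\,dx\le2\delta$ for all $t$.
\end{lemma}

\begin{proof}
Fix $t$ and let $\mathcal C=\{\dv R:\ R\in C^\infty,\ R\ge0,\ \int\tr R\le\delta\}$. Suppose that $-f(t)$ is not in the $L^4$-closure of $\mathcal C$. Then some $\varphi\in L^{4/3}$ satisfies $-\int f\cdot\varphi>\sup_{g\in\mathcal C}\int g\cdot\varphi$. Since $\mathcal C$ is stable under mollification, we may take $\varphi$ smooth. The supremum is then $\delta\Lambda(\varphi)$, which is a contradiction.

A partition of unity in time now gives a continuous $R_1\ge0$ with $\int\tr R_1\le\delta$ and with $f+\dv R_1$ arbitrarily small in $C([0,T];L^4)$. Solve $\dv\DD w=-(f+\dv R_1)$. Then $\DD w$ is small in $C([0,T];W^{1,4})$, and hence uniformly. Take $R=R_1+\DD w+\frac\delta3I$.
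\end{proof}

\begin{lemma}\label{burgers}
There is a $c_0\in(0,\frac12)$, depending only on $\nu/\mu$, with the following property. If $v_0$ is smooth and $t\Lambda(v_0)\le c_0$, then the solution of $\partial_tv+v\cdot\nabla v=0$, $v(0)=v_0$, is smooth on $[0,t]$, and
\[
\Lambda(v(t))\le\frac{\Lambda(v_0)}{(1-t\Lambda(v_0))^2},\qquad \cD(v(t))\le\tfrac54\,\cD(v_0).
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(v_0)$ and $A_0=\nabla v_0$. If $\Lambda=0$ then $v_0$ is constant, so assume $\Lambda>0$. The map $x+tv_0(x)$ is strongly monotone, and hence a diffeomorphism. Along it, $A=\nabla v$ equals $A_0(I+tA_0)^{-1}$. For $\xi=(I+tA_0)\zeta$ we have $\xi\cdot A\xi\ge-\Lambda|\zeta|^2$ and $|\xi|\ge(1-t\Lambda)|\zeta|$. This proves the first bound.

Write $A\xi=B\xi+w\times\xi$, with $B=\DD v$ and $w=\frac12\operatorname{curl}v$. The material derivative of $A$ is $-A^2$, so
\[
\frac d{dt}\|A\|_2^2=\int q(A)\,dx,\qquad q(A)=(\tr A)|A|^2-2A:A^2=(\tr B)|B|^2-2\tr B^3+2w\cdot Bw .
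\]
If $B\ge0$ has eigenvalues $b_i$, Schur's inequality gives
\[
(\tr B)|B|^2-2\tr B^3=\sum_{i\ne j}b_i^2b_j-\sum_ib_i^3\le3\det B .
\]
Since $\det A=\det B+w\cdot Bw$, it follows that $q(A)\le3\det A$ when $B\ge0$. In general we remove the negative part of $B$, whose norm is at most $C\min\{\Lambda,|A|\}$. Both sides are cubic forms, so $q(A)\le3\det A+C\Lambda|A|^2$. As $\int\det A=0$,
\begin{equation}\label{gradv}
\|\nabla v(t)\|_2^2\le e^{Ct\Lambda}\|A_0\|_2^2 .
\end{equation}

In view of \eqref{Dform}, it remains to bound the curl from below. We use the higher integrability of nonnegative minors, an idea due to M\"uller \cite{Mu}. The null Lagrangian $\sigma_2(A)=\frac12((\tr A)^2-\tr A^2)$ satisfies
\[
\sigma_2(A_0)=\sigma_2(B_0)+|w_0|^2\ge|w_0|^2-C\Lambda|A_0| .
\]
Let $G_\lambda=\{\mathcal M|A_0|>\lambda\}$, where $\mathcal M$ is the maximal operator. Then $\sum_j(2^j\Lambda)^2|G_{2^j\Lambda}|\le C\|A_0\|_2^2$. Given $J\in\mathbb N$, we may thus choose $\lambda\in[2^J\Lambda,4^J\Lambda]$ with $\lambda^2|G_\lambda|\le C\|A_0\|_2^2/J$.

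By Lipschitz truncation \cite{AF}, there is a periodic $v^\lambda$ with $|\nabla v^\lambda|\le C\lambda$ that agrees with $v_0$ outside $G_\lambda$. Both $\sigma_2(A_0)$ and $\sigma_2(\nabla v^\lambda)$ have integral zero, so their integrals over $G_\lambda$ coincide. Hence
\[
\int_{G_\lambda}|w_0|^2\le C\lambda^2|G_\lambda|+C\Lambda\int_{G_\lambda}|A_0|\le C\Big(\frac1J+\frac\Lambda\lambda\Big)\|A_0\|_2^2 .
\]
Outside $G_\lambda$ we have $|A_0|\le\lambda$. If $c_0\le4^{-J}/J$, then on that set the Jacobian is $1+O(1/J)$ and $|A-A_0|\le C|A_0|/J$ along characteristics. Therefore $\|w(t)\|_2^2\ge\|w_0\|_2^2-C\|A_0\|_2^2/J$. Combine this with \eqref{Dform} and \eqref{gradv}, and take $J$ large.
\end{proof}

\section{Existence of a solution to the relaxed problem}\label{sec:sub}

In this section $\gamma\ge1$ is arbitrary. We first prove the following result.

\begin{proposition}\label{gal}
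Let \eqref{data} hold, let $u_0$ be a trigonometric polynomial, and let $\delta\in(0,1)$. There is a pair with these data such that $E(t)+\int_0^t\cD\le E(0)$ and $\cN(f(t))\le2\delta$ for all $t\in[0,T]$.
\end{proposition}

\subsection{A Galerkin approximation}
Let $\eta\in(0,1)$ and $\Lambda_0=\Lambda(u_0)+2$, and define the convex functional
\[
\Phi(v)=\delta(\Lambda(v)-\Lambda_0)_++\eta(\Lambda(v)-\Lambda_0)_+^2 .
\]
Let $V_N\ni u_0$ be the space of trigonometric vector fields of degree at most $N$ in each variable. Mollify $\Phi$ on $V_N$ with a kernel that is radial for the $L^2$ norm and supported where $\Lambda\le1/N$. The result $\Phi_N$ is smooth and convex. It is invariant under translations in $x$ and under addition of constants, it vanishes near $0$ and near $u_0$, and
\[
\Phi\le\Phi_N\le\Phi+C(1+\Lambda)/N .
\]
We seek a pair with data $(\rho_0,u_0)$ such that $u(t)\in V_N$ and
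\begin{equation}\label{G}
\int f\cdot v\,dx+\langle\Phi_N'(u),v\rangle=0\qquad\forall v\in V_N .
\end{equation}
Below, $C$ may depend on the data, $T$ and $\delta$, but not on $\eta$ or $N$. The constant $C_\eta$ may depend on $\eta$ as well.

The usual fixed-point argument gives a smooth local solution. Taking $v=u$ yields
\begin{equation}\label{Gen}
E(t)+\int_0^t\big[\cD(u)+\Phi(u)\big]\le E(0).
\end{equation}
Hence $\int\Lambda(u)\,dt\le C$ and $\int\Lambda(u)^2dt\le C_\eta$. Since $\dv u\ge-3\Lambda(u)$, we have $\rho\le C$. Mass and momentum are conserved, so the mean of $u$ is bounded by $C(1+\operatorname{osc}u)$. For fixed $N$ these bounds keep $\rho$ away from zero, and the solution extends to $[0,T]$.

With a large constant $K_0\ge1$, independent of $\eta$ and $N$, set
\[
y=K_0+\tfrac12\cD(u)+\Phi(u),\qquad \tilde y=K_0+\tfrac12\cD(u)+\Phi_N(u)-\int p\dv u,\qquad z=\|\nabla\rho\|_2^2,
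\]
and $\mathsf w=1+\|u\|_\infty^2$. Then $C^{-1}y\le\tilde y\le Cy$, $\Lambda(u)\le Cy$ and $\int_0^Ty\le C$. By Lemma \ref{osl},
\begin{equation}\label{w}
\mathsf w\le C(1+\Lambda(u)^2),\qquad \mathsf w\le Cy^{4/3}.
\end{equation}

\subsection{$N$-independent bounds}
Convexity and translation invariance give $\Phi_N(e^{s\Delta}u)\le\Phi_N(u)$ for $s>0$, and so $\langle\Phi_N'(u),-\Delta u\rangle\ge0$. Taking $v=-\Delta u$ in \eqref{G}, we obtain
\begin{equation}\label{H2}
\|\nabla^2u\|_2^2\le C\big(\|\sqrt\rho\,u_t\|_2^2+\mathsf wy+z\big).
\end{equation}
Taking $v=u_t$, and using $p_t=-u\cdot\nabla p-\gamma p\dv u$, we obtain
\begin{equation}\label{yt}
\tilde y'+\tfrac12\|\sqrt\rho\,u_t\|_2^2\le C(\mathsf wy+z).
\end{equation}
The continuity equation gives
\[
\tfrac12z'=-\int\Big[\tfrac12(\dv u)|\nabla\rho|^2+\nabla\rho\cdot\DD u\,\nabla\rho+\rho\nabla\dv u\cdot\nabla\rho\Big]\le\tfrac52\Lambda(u)z+C\|\nabla^2u\|_2\sqrt z .
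\]
Together these three estimates imply
\begin{equation}\label{yz}
(\tilde y+z)'+\tfrac14\|\sqrt\rho\,u_t\|_2^2\le C(1+\Lambda(u))z+C\mathsf wy .
\end{equation}

\begin{lemma}\label{Nind}
We have $\sup_{[0,T]}(y+z+\|f\|_2)\le C_\eta$.
\end{lemma}

\begin{proof}
By \eqref{w}, $\int\mathsf w\,dt\le C_\eta$. Thus \eqref{yz} and \eqref{H2} bound $y$, $z$ and $\int\|\nabla^2u\|_2^2dt$ by $C_\eta$. Consequently $\Lambda(u)$, $\|u\|_\infty$, $\|\rho_t\|_2$ and $\|p_t\|_2$ are also bounded by $C_\eta$.

Differentiate \eqref{G} in time and take $v=u_t$. Since $\Phi_N''\ge0$,
\[
\tfrac12\frac d{dt}\|\sqrt\rho\,u_t\|_2^2+\cD(u_t)\le-\int\big[2\rho\,u_t\cdot(u\cdot\nabla)u_t+\rho_t\,u_t\cdot(u\cdot\nabla)u+\rho\,u_t\cdot\DD u\,u_t-p_t\dv u_t\big].
\]
The second term on the right is at most $C_\eta\|\nabla u\|_3\|u_t\|_6$, and $\|u_t\|_6\le C(\|\nabla u_t\|_2+\|\sqrt\rho\,u_t\|_2)$. The third is at most $\Lambda(u)\|\sqrt\rho\,u_t\|_2^2$. The right-hand side is therefore bounded by
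\[
\tfrac12\cD(u_t)+C_\eta\big(1+\|\nabla^2u\|_2^2+\|\sqrt\rho\,u_t\|_2^2\big).
\]
Because $\Phi_N'(u_0)=0$, equation \eqref{G} gives $\|\sqrt\rho\,u_t(0)\|_2\le C$. Gronwall's inequality now bounds $\|\sqrt\rho\,u_t\|_2$, and \eqref{H2} then bounds $\|f\|_2$.
\end{proof}

Let $v$ be any smooth field. Test \eqref{G} with $u-\mathcal K_N*v$, and use convexity together with Lemmas \ref{osl} and \ref{Nind}. This gives
\begin{equation}\label{VI}
\int f\cdot(u-v)\,dx\le\Phi(v)-\Phi(u)+C_\eta(\eps_N+N^{-1})(1+\Lambda(v)).
\end{equation}

\subsection{$\eta$-independent bounds}
We extend $y$ and $\tilde y$ to negative times by their initial values.

\begin{lemma}\label{rev}
There is a $c_1>0$, independent of $\eta$, such that for all sufficiently large $N$ (depending on $\eta$),
\begin{equation}\label{reverse}
\int_s^ty\le2(t-s)\,y(s)\qquad\text{whenever }s<t\le T\text{ and }\int_s^ty\le c_1 .
\end{equation}
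\end{lemma}

\begin{proof}
The case $s<0$ follows from the case $s=0$, so let $s\ge0$. If $(t-s)y(s)>c_1$, there is nothing to prove. Otherwise $(t-s)\Lambda(u(s))\le Cc_1$. Let $v$ solve $\partial_tv+v\cdot\nabla v=0$ with $v(s)=u(s)$. For $c_1$ small, Lemma \ref{burgers} shows that on $[s,t]$
\[
\cD(v)\le\tfrac54\cD(u(s)),\qquad \Phi(v)\le\tfrac54\Phi(u(s))+1,\qquad \exp\Big(2\int_s^t\Lambda(v)\Big)\le\tfrac85 .
\]
Put $H=\frac12\int\rho|u-v|^2$. Since $v$ has no acceleration,
\[
H'=\int f\cdot(u-v)+\int p\dv(u-v)-\int S(u):\nabla(u-v)-\int\rho(u-v)\cdot\DD v\,(u-v).
\]
For the second and third terms we use
\[
\int p\dv(u-v)\le\tfrac12\cD(u-v)+C_1,\qquad \int S(u):\nabla(u-v)=\tfrac12\big[\cD(u)-\cD(v)+\cD(u-v)\big].
\]
Here $C_1$ depends only on the upper bound for $\rho$ and the physical constants. As $\Lambda(v)\le C_\eta$, the last term in \eqref{VI} is at most $1$ for large $N$. Choosing $K_0\ge4(C_1+2)$, we find that
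\[
H'+y\le2\Lambda(v)H+\tfrac54\,y(s).
\]
Multiply by the integrating factor and integrate, using $H(s)=0$ and $H(t)\ge0$.
\end{proof}

\begin{lemma}\label{etaind}
For $N$ as in Lemma \ref{rev}, $\sup_{[0,T]}y\le C$.
\end{lemma}

\begin{proof}
Fix $t\in[0,T]$ and let $Y=\max_{s\le t}y(s)$. By \eqref{yz}, \eqref{w} and $\int y\le C$, we have $z\le CY^{4/3}$ on $[0,t]$. Then \eqref{yt} gives $\tilde y'\le CY^{4/3}y$. Integrate from $s$ to $t$, and average over $s\in(t-h,t)$ with $h=Y^{-4/3}$:
\begin{equation}\label{loc}
y(t)\le CY^{4/3}\int_{t-h}^ty .
\end{equation}
Next, \eqref{reverse} says that $s\mapsto(t-s)^{-1/2}\int_s^ty$ is nonincreasing as long as $\int_s^ty\le c_1$. Thus
\begin{equation}\label{morrey}
\int_{t-h}^ty\le c_1\Big(\frac h{t-s}\Big)^{1/2}\qquad\text{if }h\le t-s\text{ and }\int_s^ty\le c_1 .
\end{equation}

Choose $s_{-1}<0=s_0<s_1<\dots<s_J=T$ so that $y$ has integral $c_1/2$ over each subinterval, except possibly a smaller integral over the last. Then $J\le C$. Let $Y_j=\max_{s\le s_j}y(s)$, so that $Y_0=y(0)\le C$.

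Suppose $Y_{j+1}>Y_j$, and let $Y_{j+1}=y(t)$ with $t\in(s_j,s_{j+1}]$. Then $t-s_{j-1}\ge c_1/(2Y_j)$. If $h=Y_{j+1}^{-4/3}$ exceeds $t-s_{j-1}$, then $Y_{j+1}\le CY_j^{3/4}$. Otherwise \eqref{loc} and \eqref{morrey}, with $s=s_{j-1}$, give $Y_{j+1}\le CY_{j+1}^{2/3}Y_j^{1/2}$. In both cases $Y_{j+1}\le CY_j^{3/2}$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gal}]
By Lemma \ref{etaind}, $\Lambda(u)\le C$. Take $v=u+\varphi$ in \eqref{VI}, with $\Lambda(\varphi)\le1$. This gives
\[
\cN(f)\le\delta+C\eta+C_\eta(\eps_N+N^{-1}).
\]
Choose $\eta$ small and then $N$ large. The energy bound is \eqref{Gen}.
\end{proof}

\begin{theorem}\label{subsol}
Let $\gamma\ge1$ and let \eqref{data} hold. There is a $t_1>0$, depending only on the data and the physical constants, with the following property. For all $T,\delta>0$ there exist a pair $(\bar\rho,\bar u)$ and a continuous $R\ge0$ such that
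\[
\partial_t(\bar\rho\bar u)+\dv(\cT(\bar\rho,\bar u)+R)=0,\qquad \int\tr R\,dx\le\delta,\qquad \bar E(t)+\int_0^t\cD(\bar u)\le E(0)+\delta
\]
on $[0,T]$. The pair is the classical solution of {\rm(P)} for $t\le t_1$, and $R=0$ for $t\le t_1/2$.
\end{theorem}

\begin{proof}
Let $(\rho^c,u^c)$ be the smooth local solution \cite{MN}, defined on $[0,2t_1]$. We may assume that $T>2t_1$. Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le t_1$ and $\chi(2t_1)=1$. Put $\bar u=u^c+\chi(\mathcal K_n*u^c-u^c)$, and let $\bar\rho$ solve the continuity equation with this velocity. As $n\to\infty$, this pair converges to $(\rho^c,u^c)$ with all derivatives. Fix $n$ so that the residual and the energy error are small, and continue from time $2t_1$ by Proposition \ref{gal}.

The resulting velocity has a corner at $t=2t_1$. Round it off on an interval of length $h$, so that $\partial_t\bar u$ there is a convex combination of the two one-sided derivatives up to $o(1)$, and solve the continuity equation again. As $h\to0$, the new residual on this interval is within $o(1)$ of a convex combination of the two one-sided residuals. Elsewhere it changes by $o(1)$. Since $\cN$ is sublinear, $\sup_t\cN(f)$ remains as small as we wish.

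Now apply Lemma \ref{dual}. As $f=0$ for $t\le t_1$, we may multiply $R$ by a cut-off in time that vanishes for $t\le t_1/2$ and equals $1$ for $t\ge t_1$.
\end{proof}

\section{Replacing the stress by particles}\label{sec:par}

From now on $1\le\gamma<\frac{17}{16}$. The aim of this section is the following result.

\begin{proposition}\label{step}
Let $(\rho,u)$ be a pair, $t_0\in[0,T)$ and $\eps>0$. Let $A\ge0$ be a continuous field that vanishes for $t\le t_0$. Then there exist a pair $(\rho',u')$ and a continuous symmetric field $W$, with $(\rho',u',W)=(\rho,u,0)$ for $t\le t_0$, such that
\begin{equation}\label{stepeq}
\partial_t(\rho'u'-\rho u)+\dv\big(\cT(\rho',u')-\cT(\rho,u)-A+W\big)=0,
\end{equation}
and, for all $t\in[0,T]$,
\begin{subequations}
\begin{gather}
\rho'\ge\rho-\eps,\qquad \|\rho'-\rho\|_{4/3}+\|u'-u\|_{H^1}\le\eps,\qquad W\ge-\eps I,\label{sa}\\
\|W\|_1\le\eps,\qquad \Big|\int\big(\rho'|u'|^2-\rho|u|^2-\tr A\big)\Big|\le\eps,\qquad
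\|\rho'u'\otimes u'-\rho u\otimes u\|_1\le\int\tr A+\eps .\label{sb}
\end{gather}
\end{subequations}
\end{proposition}

We first treat the stress produced by one particle circulating in a tube. Let $\Xi(\theta,y)$ be a smooth embedding of $\T\times[0,1]^2$ into a small ball in $\T^3$. Let $\Sigma$ be the bounded density of the push-forward of $\partial_\theta\Xi\otimes\partial_\theta\Xi\,d\theta\,dy$ under $\Xi$. Let $\Sigma^+\ge\Sigma$ be continuous, and put
\[
\varpi=\max\Big||\partial_\theta\Xi|^2-\int\tr\Sigma^+\Big| .
\]

\begin{lemma}\label{tube}
Let $a(t)\ge0$ be continuous and vanish for $t\le t_0$. Then Proposition \ref{step} holds for $A=a\Sigma^+$, with $\varpi a(t)$ added to each right-hand side in \eqref{sb}.
\end{lemma}

\subsection{The construction}
Fix $\beta$ with $2(\gamma-1)<\beta<\frac18$. Then fix $\sigma>0$ so small that
\[
2(\gamma-1)+5\sigma<\beta,\qquad 4\beta+5\sigma<\tfrac12,\qquad 2\beta+4\sigma<\tfrac13 .
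\]
The particle will have radius $r\to0$, mass $m$ and speed of order $U$. It will interact with the surrounding fluid up to distance $\ell$. We set
\begin{gather*}
m=r^{1-2\sigma},\qquad U=m^{-1/2},\qquad \ell=r^\beta,\qquad N=\lceil r^{-\sigma}/\ell\rceil,\\
F_1=\frac{r^{2\sigma}}\ell,\qquad F_0=\ell^3F_1,\qquad t_a=\frac{r^{-3\sigma}\ell}U,\qquad t_*=\frac{r^{-4\sigma}}{U\ell^2}.
\end{gather*}
Here $t_a$ is an acceleration time and $t_*$ an averaging time. We have $r^{2/3}\ll t_a\ll\ell$, and
\begin{equation}\label{par}
t_*\ell^{-2}\to0,\qquad mU\ell^{-4}\to0,\qquad t_a\ell^{-3}=r^\sigma t_*,\qquad N^2/U\le Cr^{2\sigma}t_* .
\end{equation}
Choose a smooth $g>0$ on $\R$, constant near $\pm\infty$, with $|g^2-a|\le\eps$; here $a$ is extended by constants. In the estimates below, $C$ is independent of $r$, and $o(1)$ refers to $r\to0$, uniformly in $t$. Constants that multiply $\eps$ depend only on $\Xi$ and $\Sigma^+$.

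\emph{The path.} Let $Z$ be the $1$-periodic triangle wave with range $[0,1]$, and let $Z_N$ be its mollification at scale $1/N$. The curve
\[
\Gamma(\theta)=\Xi\big(\theta,Z_N(\theta/N),Z_N(\theta/N^2)\big)
\]
has period $N^2$ and satisfies $|\Gamma'|+|\Gamma''|\le C$. Let $\phi\in C_c^\infty(B_1)$ be radial and nonnegative, with $\int\phi=1$ and $|\nabla\phi|\le C\phi^{1-\sigma/6}$; a high power of a cut-off function will do. Write $\phi_s=s^{-3}\phi(\cdot/s)$. Over any period,
\begin{equation}\label{equi}
\frac1{N^2}\int\phi_\ell(x-\Gamma)\,\Gamma'\otimes\Gamma'\,d\theta=\phi_\ell*\Sigma(x)+O(r^\sigma),\qquad
\frac1{N^2}\big|\{\theta:|x-\Gamma|\le3\ell\}\big|\le C\ell^3 .
\end{equation}
To see this, write $\theta=\theta'+i+Nj$, with $\theta'\in[0,1)$ and integers $0\le i,j<N$. For every $y$ in the square $(i,j)/N+[0,1/N]^2$, the vectors $\Gamma(\theta)$ and $\Gamma'(\theta)$ are within $C/N$ of the values of $\Xi$ and $\partial_\theta\Xi$ at $(\theta',Z(y_1),Z(y_2))$. Moreover, $Z$ preserves the uniform measure, $\Xi$ has nonvanishing Jacobian, and $1/(N\ell)\le r^\sigma$.

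\emph{The timetable.} Put $t_2=t_0+4\ell$. Let $\chi_0,\chi_1,\chi_2$ increase smoothly from $0$ to $1$ on the intervals
\[
[t_0+\ell,t_0+2\ell],\qquad [t_2-2t_a,t_2-t_a],\qquad [t_2,t_2+t_a],
\]
respectively, with $|\dot\chi_2|\le C/t_a$. Let $s(t)$ be the mollification at scale $r^{2/3}$ of $\min\{\ell,\max\{r,t_2-r^{2/3}-t\}\}$. Then $|\dot s|\le1$ and $|\ddot s|\le Cr^{-2/3}$, and
\[
s=\ell\ \text{ for }t\le t_2-2\ell,\qquad s\ge t_a/2\ \text{ for }t\le t_2-t_a,\qquad s=r\ \text{ for }t\ge t_2 .
\]
The centre of the particle is $X=\Gamma(\theta(t))$, where $\dot\theta=Ug\chi_2$. The particle is thus compressed while at rest, and launched at time $t_2$. Write $z=x-X(t)$ and $F=F_0\chi_0+F_1\chi_1$.

\emph{The particle and its halo.} The mass of the particle is borrowed from the ball of radius $\ell$ around it. Put
\[
\rho_c=m\phi_s(z),\qquad V=\dot X+\frac{\dot s}sz,\qquad \rho_h=m\phi_\ell(z).
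\]
Both $(\rho_c,V)$ and $(\rho_h,\dot X)$ solve the continuity equation, and
\[
\partial_t(\rho_cV-\rho_h\dot X)+\dv(\rho_cV\otimes V-\rho_h\dot X\otimes\dot X)=m(\phi_s-\phi_\ell)\ddot X+m\frac{\ddot s}sz\phi_s .
\]
Let $w$ be the radial gradient field with $\dv w=\phi_s-\phi_\ell$. It vanishes for $|z|\ge\ell$, and $|w|\le C(|z|+s)^{-2}$. Write $z\phi(z)=-\nabla\phi^\sharp(z)$ with $\phi^\sharp\in C_c^\infty(B_1)$. The right-hand side above is then $-\dv B$, where
\[
B=-m\big(\ddot X\otimes w+w\otimes\ddot X-(\ddot X\cdot w)I\big)+m\ddot s\,s^{-2}\phi^\sharp(z/s)I .
\]

\emph{The confining stress.} Let $H=(|z|^2+r^2)^{\sigma/2}$, viewed also as a function of $|z|$. The eigenvalues of $\Delta H\,I-\nabla^2H$ are $2H'/|z|$ and $H''+H'/|z|$. Both are at least $\sigma^2(|z|^2+r^2)^{\sigma/2-1}$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and put
\[
\Pi=\sigma^{-2}r^{-\sigma}(I\Delta-\nabla^2)\big(\chi(z/\ell)H\big).
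\]
Choose a nonnegative $k\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and let $k_\ell=\ell^{-3}k(z/\ell)$. Then $\dv\Pi=0$, $\|\Pi\|_1\le Cr^{-\sigma}\ell$, and
\[
\Pi\ge(|z|+r)^{-2}1_{\{|z|\le\ell\}}I-C_0r^{-\sigma}\ell\,k_\ell I .
\]
Consequently the field $\Pi^+=F\Pi+C_0r^\sigma\chi_1k_\ell I$ satisfies
\begin{equation}\label{Pi}
\Pi^+\ge F(|z|+r)^{-2}1_{\{|z|\le\ell\}}I-o(1)I,\qquad \|\Pi^+\|_1=o(1).
\end{equation}

\emph{The reaction of the surrounding fluid.} Put
\[
Q=\rho_h\dot X\otimes\dot X+C_0r^\sigma\chi_1k_\ell I ,
\]
and let $\bar Q(t)$ be the average of $Q$ over $[t-t_*/2,t+t_*/2]$. Let $\Psi$ be the convolution of $Q$ in time with $-(t_*/2-|t|)_+^2/(2t_*)$. Then $\partial_t^2\Psi=Q-\bar Q$. We define
\[
\tilde\rho=\rho-\rho_h+\dv\dv\Psi,\qquad \tilde\rho\tilde u=\rho u-\rho_h\dot X-\partial_t\dv\Psi,\qquad
\rho'=\tilde\rho+\rho_c,\qquad \rho'u'=\tilde\rho\tilde u+\rho_cV .
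\]
The continuity equation holds for $(\rho',u')$, and \eqref{stepeq} holds with
\begin{equation}\label{W}
W=\rho_cV\otimes V+B+\Pi^+-\bar Q+A-\cT(\rho',u')+\cT(\rho,u).
\end{equation}

\subsection{The estimates}
\begin{proof}[Proof of Lemma \ref{tube}]
For $t\le t_2-2\ell$ the pair is unchanged and $W=A+F_0\chi_0\Pi$, where $a=o(1)$. The assertions are then clear, so we consider later times, for which $\chi_0=1$.

We have $|\nabla^jQ|\le C\ell^{-3-j}1_{\{|z|\le3\ell\}}$ for $j\le3$. By \eqref{par}, the interval $[t_2-2t_a,t_2+t_a]$ contributes $O(r^\sigma t_*\ell^{-j})$ to any time integral of this quantity. Before that interval $Q=0$. After it, $dt=d\theta/(Ug)$ and
\[
\rho_h\dot X\otimes\dot X=g^2\phi_\ell(x-\Gamma)\,\Gamma'\otimes\Gamma' .
\]
The part of an averaging window that lies after $t_2+t_a$ is covered by at most $1+Ut_*N^{-2}\max g$ periods, the maximum being taken over the window. Here $Ut_*N^{-2}\to\infty$. Hence \eqref{equi} gives
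\begin{equation}\label{Qbar}
\bar Q\le g^2\Sigma^++o(1)I,\qquad |\nabla^j\partial_t\Psi|\le Ct_*\ell^{-j},\qquad |\nabla^j\Psi|\le Ct_*^2\ell^{-j}\qquad(j\le3).
\end{equation}
By \eqref{par}, it follows that $(\tilde\rho,\tilde u)\to(\rho,u)$ in $C([0,T];C^1)$. In particular $\rho'\ge\rho-o(1)$. Also $\|\rho_c\|_{4/3}^{4/3}\le Cm^{4/3}/r\to0$.

Next, $u'-\tilde u=\alpha(V-\tilde u)$, where $\alpha=\rho_c/\rho'$ is supported in $|z|\le s$. The choice of $\phi$ and the bound $m/s^3\le r^{-3}$ give
\[
\alpha+s|\nabla\alpha|\le C\kappa,\qquad \kappa=\min\{m/s^3,r^{-\sigma/2}\}.
\]
Therefore $|\nabla(u'-\tilde u)|\le C\kappa(1+|\dot X|)/s$. For $t\le t_2$ we have $\dot X=0$ and $s\kappa\le r^{1/3-\sigma}$. For $t\ge t_2$ we have $s=r$ and $|\dot X|\le CU$. In both cases
\begin{equation}\label{visc}
\|u'-\tilde u\|_{H^1}=o(1),\qquad s^2|\nabla(u'-\tilde u)|\le Cr^{1/3-\sigma}=o(F_0).
\end{equation}

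The convective term is
\begin{equation}\label{conv}
\rho'u'\otimes u'=\tilde\rho\tilde u\otimes\tilde u+\rho_cV\otimes V-G,\qquad G=\tilde\rho\,\alpha\,(V-\tilde u)\otimes(V-\tilde u)\ge0,
\end{equation}
and $\|G\|_1\le Cs^3(1+|\dot X|)^2=o(1)$. Inserting this into \eqref{W} gives, with a uniformly small remainder,
\[
W=G+\Pi^++(A-\bar Q)+B_1+o(1),\qquad B_1=B-(p(\rho')-p(\tilde\rho))I+S(u'-\tilde u).
\]
We claim that
\begin{equation}\label{B1}
|B_1|\le o(1)\,F\,(|z|+r)^{-2}1_{\{|z|\le\ell\}} .
\end{equation}
The viscous term is covered by \eqref{visc}. For $B$, note that $m|\ddot s|\le Cr^{1/3-2\sigma}=o(F_0)$, that $\ddot X=0$ for $t\le t_2$, and that
\[
m|\ddot X|\le C\big(1+1/(Ut_a)\big)\le Cr^\sigma F_1 .
\]
The pressure term is supported in $|z|\le s$, and
\[
s^2|p(\rho')-p(\tilde\rho)|\le Cs^2(\rho_c+\rho_c^\gamma)\le Cr^{-2(\gamma-1)-2\sigma\gamma}\,\frac rs=o(F_1)\,\frac rs .
\]
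For $t\ge t_2-t_a$ we have $F\ge F_1$. For earlier times, $r/s\le2r/t_a\le2\ell^3$, and $F\ge F_0=\ell^3F_1$. This proves \eqref{B1}.

Combining \eqref{Pi}, \eqref{Qbar} and \eqref{B1}, we obtain $W\ge-(C\eps+o(1))I$.

It remains to prove \eqref{sb}. Both $\int\rho_c|V|^2$ and $\int\tr Q$ equal
\[
m|\dot X|^2+o(1)=g^2\chi_2^2|\partial_\theta\Xi|^2+o(1).
\]
Since $a=o(1)$ where $\chi_2<1$, this differs from $\int\tr A$ by at most $\varpi a+C\eps+o(1)$. The same is true of $\int\tr\bar Q$, by the uniform continuity of $a$. The last two bounds in \eqref{sb} now follow from \eqref{conv}. Moreover, $\int\tr W\le\varpi a+C\eps+o(1)$, and together with the lower bound on $W$ this controls $\|W\|_1$. Take $r$ small and rename $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
A small uniform error in $A$ that vanishes for $t\le t_0$ can be included in $W$. By partitions of unity and diagonalization, we may therefore assume that $A$ is a finite sum of terms $a(t)\zeta(x)\,\xi\otimes\xi$. Here $|\xi|=1$, the functions $a,\zeta\ge0$ are continuous, and $a=0$ for $t\le t_0$.

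Fix such a term and a number $\eps'>0$. Take a thin ellipse of length $1$ with major axis parallel to $\xi$, parametrized by arc length, and let $\Xi$ parametrize a thin tube around it in $\R^3$. We can arrange that $\Sigma^+$ has compact support, that $|\int\Sigma^+-\xi\otimes\xi|\le\eps'$, and that $\varpi\le\eps'$.

The field $h^{-3}\Sigma^+((x-x_0)/h)$ is $h^{-2}$ times the field associated with the tube $x_0+h\Xi$. Lemma \ref{tube} therefore applies to $a(t)$ times this field, with error $\eps'a(t)$. As $h\to0$,
\[
\int\zeta(x_0)\,h^{-3}\Sigma^+\big((x-x_0)/h\big)\,dx_0\to\zeta(x)\int\Sigma^+\qquad\text{uniformly in }x .
\]
For fixed $h$, the Riemann sums of this integral converge uniformly.

Thus $A$ is within $C\eps'$ of a finite sum of fields covered by Lemma \ref{tube}, and their errors add up to at most $C\eps'$. The constant depends only on the original finite sum. Apply the lemma to these fields one after another, each time to the pair just constructed and with a sufficiently small $\eps$. Adding the estimates and taking $\eps'$ small completes the proof.
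\end{proof}

\section{Existence of a solution to (P)}\label{sec:P}

To prepare for Section \ref{sec:pol}, we allow an extra stress $\tau[u]$ in the momentum equation; for problem (P) it is zero. We assume that $\tau$ assigns to the velocity of each pair a continuous symmetric field, whose value at time $t$ depends only on $u|_{[0,t]}$. We also assume the following for velocities of pairs.
\begin{itemize}
\item[(T1)] If $u_n$ is Cauchy in $C([0,T];H^1)$, then $\tau[u_n]$ is Cauchy in $C([0,T];L^1)$ and bounded in $L^2((0,T)\times\T^3)$.
\item[(T2)] If $u_n\to u$ in $C([0,T];H^1)$, and $u$ is also the velocity of a pair, then $\tau[u_n]\ge\tau[u]-o(1)I$ uniformly.
\end{itemize}
By (T1), $\tau$ extends continuously to limits of such velocities, and $\int_0^t\!\int\tau[u_n]:\nabla u_n$ converges uniformly in $t$.

A \emph{subsolution} is a pair together with a continuous field $R$, positive definite for $t>0$, such that
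\[
\partial_t(\rho u)+\dv(\cT(\rho,u)-\tau[u]+R)=0 .
\]
For fixed $\vartheta\in(0,1]$ we associate with it the function
\[
\cE(t)=E(t)+\int_0^t\Big[\vartheta\cD(u)+\int\tau[u]:\nabla u\,dx\Big]+\frac12\int\tr R(t)\,dx .
\]

\begin{proposition}\label{iter}
Let $(\bar\rho,\bar u,\bar R)$ be a subsolution, with associated function $\bar\cE$, and let $\eps>0$. Then \eqref{P}, with $\cT-\tau[u]$ in place of $\cT$, has a weak solution with the same initial data as $(\bar\rho,\bar u)$, such that
\[
\rho\in C([0,T];L^{4/3}),\qquad u\in C([0,T];H^1),\qquad \rho|u|^2\in C((0,T];L^1),
\]
$\rho\ge\bar\rho-\eps$, $\|\rho-\bar\rho\|_{4/3}+\|u-\bar u\|_{H^1}\le\eps$, and
\begin{equation}\label{profile}
E(t)+\int_0^t\Big[\vartheta\cD(u)+\int\tau[u]:\nabla u\,dx\Big]=\bar\cE(t)\qquad(0<t\le T).
\end{equation}
\end{proposition}

\begin{proof}
We construct subsolutions $(\rho^n,u^n,R^n)$ with $\cE^n=\bar\cE$, starting from $(\bar\rho,\bar u,\bar R)$ at $n=1$. Put $s_n=2^{-n}T$. Choose $\eta_n\in(0,2^{-n})$ with $R^n\ge\eta_nI$ on $[s_n,T]$. Let $\chi_n(t)\in[0,1]$ be continuous, equal to $0$ for $t\le s_n$ and to $1$ for $t\ge2s_n$. Apply Proposition \ref{step} with
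\[
A^n=\chi_n(R^n-\eta_nI),\qquad t_0=s_n,
\]
and with a tolerance $\eps_n\le2^{-n}\eps$. Call the new pair $(\rho^{n+1},u^{n+1})$, and set
\[
R^{n+1}=R^n-A^n+W+\tau[u^{n+1}]-\tau[u^n]+c(t)I ,
\]
where $c$ is determined by $\cE^{n+1}=\bar\cE$. The function $c$ is continuous and vanishes for $t\le s_n$.

By \eqref{sb}, the gain in kinetic energy matches $\frac12\int\tr A^n$ up to $\eps_n$. By \eqref{sa} and (T1), the other terms of $\cE$ change by $o(1)$ as $\eps_n\to0$; here we use $\gamma<\frac43$ for the term $\int P(\rho)$. Hence $c\to0$ uniformly as $\eps_n\to0$.

On $[s_n,T]$ we have $R^n-A^n\ge\eta_nI$. Thus, by \eqref{sa} and (T2), $R^{n+1}$ is positive definite for $t>0$ once $\eps_n$ is small. We may also arrange that
\[
\int\tr R^{n+1}\le\int\tr(R^n-A^n)+2^{-n}\quad\text{on }[0,T],
\]
so that $\int\tr R^{n+1}\le4\cdot2^{-n}$ on $[2s_n,T]$.

By \eqref{sa}, $(\rho^n,u^n)$ converges in $C([0,T];L^{4/3}\times H^1)$, and so $\rho^nu^n$ converges in $C([0,T];L^1)$. The bounds on $R^n$ show that $\sum_n\int\tr A^n$ is bounded on $[0,T]$ and converges uniformly on $[s,T]$ for each $s>0$. By \eqref{sb}, $\rho^nu^n\otimes u^n$ is therefore bounded in $L^\infty(0,T;L^1)$ and converges in $C([s,T];L^1)$. Its limit is $\rho u\otimes u$, by convergence in measure. Also $R^n$ is bounded in $L^\infty(0,T;L^1)$ and tends to zero in $C([s,T];L^1)$.

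We can now pass to the limit in the equations of motion, in the renormalized continuity equation, which every pair satisfies, and in $\cE^n=\bar\cE$. The initial data are never changed.
\end{proof}

We are now in a position to prove the main theorem.

\begin{theorem}\label{main}
Let $1\le\gamma<\frac{17}{16}$, $\mu^S>0$, $\mu^B\ge0$ and $T>0$, and let \eqref{data} hold.
\begin{itemize}
\item[(a)] For every $\vartheta\in(0,1)$, problem {\rm(P)} has a weak solution satisfying \eqref{lawa}.
\item[(b)] For every $\omega\in C[0,T]$ with $\omega(0)=0$ and $\omega>0$ on $(0,T]$, problem {\rm(P)} has a weak solution satisfying \eqref{lawb}.
\end{itemize}
In both cases $\rho$ is bounded below by a positive constant, and
\[
\rho\in C([0,T];L^{4/3}),\qquad u\in C([0,T];H^1),\qquad \sqrt\rho\,u\in C([0,T];L^2).
\]
\end{theorem}

\begin{proof}
Take $\tau=0$. In case (a) put $\omega=0$, and in case (b) put $\vartheta=1$. We may assume that $T>t_1$, extending $\omega$ by a constant if necessary. Let $(\bar\rho,\bar u,R)$ be given by Theorem \ref{subsol}, and put
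\[
e(t)=\omega(t)+(1-\vartheta)\int_0^t\cD(\bar u).
\]
Suppose first that $\cD(\bar u)$ vanishes on an initial interval. There $\bar u$ is constant in $x$, and also in $t$ by conservation of momentum, so that $\nabla p(\bar\rho)=0$. The data are then constant, and the constant solution proves (a). Apart from this case of (a), we have $e>0$ on $(0,T]$.

Since $\bar u$ is independent of $\delta$ on $[0,t_1]$, the function $e$ has a positive lower bound on $[t_1/2,T]$ that is independent of $\delta$. Choose $\delta$ smaller than half of this bound, and define $c(t)$ by
\[
\bar E(t)+\int_0^t\cD(\bar u)+\tfrac12\int\tr R+\tfrac32c(t)=E(0)+e(t).
\]
For $t\le t_1/2$ we have $\frac32c=e$, and for later times $\frac32c\ge e-\frac32\delta>0$. Hence $(\bar\rho,\bar u,R+cI)$ is a subsolution with $\bar\cE=E(0)+\omega$.

Proposition \ref{iter}, with $\eps<\min\bar\rho$, gives a weak solution satisfying \eqref{lawa} or \eqref{lawb}. These identities show that $\|\sqrt\rho\,u\|_2$ is continuous at $t=0$ as well. Since $\sqrt\rho\,u$ is continuous in measure, it is continuous in $L^2$.
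\end{proof}

\begin{remark}
If the classical solution exists on $[0,t']$, we may apply Theorem \ref{main} from time $t'$. The weak solution then coincides with the classical one on $[0,t']$.
\end{remark}

\begin{corollary}\label{dense}
Under the assumptions of Theorem \ref{main}, for every $\eps>0$ there are data $(\rho_*,u_*)$ with
\[
\|\rho_*-\rho_0\|_{4/3}+\|u_*-u_0\|_{H^1}+\|\sqrt{\rho_*}\,u_*-\sqrt{\rho_0}\,u_0\|_2\le\eps
\]
for which {\rm(P)} has a weak solution on $[0,T]$ satisfying $E(t)+\int_0^t\cD=E(0)$ for all $t$.
\end{corollary}

\begin{proof}
Fix $h\in(0,t_1)$ so small that the classical solution at time $h$ is within $\eps/2$ of the data. Apply Theorem \ref{main}(b) on $[0,T+h]$ with $\omega(t)=\eps'\min\{t/h,1\}$, using the tolerance $\eps'$ in Proposition \ref{iter}.

As $\eps'\to0$, the state $(\rho,u)(h)$ tends to the classical state in $L^{4/3}\times H^1$. By \eqref{lawb} the kinetic energies converge too, so $\sqrt\rho\,u(h)$ converges in $L^2$. Take $h$ as the new initial time.
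\end{proof}

\section{Existence of a solution to the polymer model}\label{sec:pol}

We consider the model of \cite{BS} on $\T^3$. The conformation vector $q=(q_1,\dots,q_K)$ ranges over a product $D$ of open balls $D_i\subset\R^3$ centred at the origin. Let $d_i=\operatorname{dist}(q_i,\partial D_i)$. The Maxwellian is the probability density $M=\prod_iM_i$, where $M_i$ is proportional to $\exp(-U_i(|q_i|^2/2))$. As in \cite{BS}, we assume that $U_i\in C^1$, $U_i'\asymp d_i^{-1}$ and $M_i\asymp d_i^{\theta_i}$ with $\theta_i>1$.

The distribution $\psi=M\hat\psi$ solves
\begin{equation}\label{FP}
\partial_t\psi+\dv_x(u\psi)+\sum_i\dv_{q_i}\big((\nabla u)q_i\psi\big)=\varepsilon_0\Delta_x\psi+\sum_{i,j}a_{ij}\dv_{q_i}(M\nabla_{q_j}\hat\psi),
\end{equation}
with no-flux conditions on $\partial D$. Here $\varepsilon_0>0$, and $(a_{ij})$ is symmetric positive definite. With $\varrho=\int_D\psi\,dq$, $k>0$ and $\mathfrak z\ge0$, the extra stress is
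\[
\tau=k\sum_i\int_D\psi\,U_i'\,q_i\otimes q_i\,dq-\big(k(K+1)\varrho+\mathfrak z\varrho^2\big)I .
\]
The polymeric free energy and its dissipation rate are
\begin{gather*}
\mathcal F=k\iint M(\hat\psi\log\hat\psi-\hat\psi+1)+\mathfrak z\|\varrho\|_2^2,\\
\cD_\psi=4k\iint M\Big[\varepsilon_0\big|\nabla_x\sqrt{\hat\psi}\big|^2+\sum_{i,j}a_{ij}\nabla_{q_i}\sqrt{\hat\psi}\cdot\nabla_{q_j}\sqrt{\hat\psi}\Big]+2\varepsilon_0\mathfrak z\|\nabla\varrho\|_2^2 .
\end{gather*}

Fix a nonnegative $\hat\psi_0\in C(\T^3\times\overline D)$. If $u$ is the velocity of a pair, the drift $b=(u,(\nabla u)q_1,\dots,(\nabla u)q_K)$ is bounded. Equation \eqref{FP} then has a unique variational solution $\psi[u]\ge0$, with $\hat\psi\in C([0,T];L^2_M)\cap L^2(0,T;H^1_M)$. This defines $\tau[u]$. Testing with $\log(\hat\psi+\eta)$ and with $\varrho$, and letting $\eta\to0$, gives the identity of \cite[Section 1]{BS},
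\begin{equation}\label{free}
\mathcal F(t)+\int_0^t\cD_\psi=\mathcal F(0)+\int_0^t\!\!\int\tau:\nabla u .
\end{equation}

\begin{lemma}\label{pol}
The field $\tau[u]$ is continuous, and $|\tau[u]|\le C_u(\|\hat\psi_0\|_\infty+\|\hat\psi_0\|_\infty^2)$. The map $\tau$ satisfies {\rm(T1)} and {\rm(T2)}.
\end{lemma}

\begin{proof}
Let $u$ range over a bounded subset of $C([0,T];H^1)$. Constants without a subscript are uniform on this set.

\emph{Moments.} For $g=1$ or $g\in C_c^\infty(D)$, the moment $\mu_g=\int\psi g\,dq$ satisfies
\[
\partial_t\mu_g-\varepsilon_0\Delta\mu_g=-\dv(u\mu_g)+\sigma_g,\qquad |\sigma_g|\le C(1+|\nabla u|)\varrho,\qquad \sigma_1=0 .
\]
The heat semigroup maps $\dv L^6$ and $L^2$ into $C^{1/4}$ with norm $O(t^{-7/8})$. Duhamel's formula and Gronwall's inequality give first $\varrho\le C$, and then a modulus of continuity for $\mu_g$ in $(t,x)$ that is independent of $u$. By approximation, the same holds for $g\in C_c(D)$.

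Integration by parts in $q$ gives $\|\tau\|_2^2\le C(1+\cD_\psi)$. With \eqref{free}, this bounds $\int\cD_\psi$ and the $L^2$ norm of $\tau$.

\emph{Stability.} Let $h_1,h_2$ be the functions $\hat\psi$ for two velocities. Put $\zeta=(h_1-h_2)/(h_1+h_2)$, and let $\mathbb A$ be the diffusion matrix in $(x,q)$. Then
\[
\frac d{dt}\iint M(h_1+h_2)\zeta^2=\iint M(h_1+h_2)\big[(1-\zeta^2)(b_1-b_2)\cdot\nabla\zeta-2\nabla\zeta\cdot\mathbb A\nabla\zeta\big]\le C\|u_1-u_2\|_{H^1}^2 .
\]
The resulting inequality is justified by replacing $h_i$ with $h_i+\eta$ and letting $\eta\to0$. Hence $u\mapsto\psi[u]$ is Lipschitz from $C([0,T];H^1)$ to $C([0,T];L^1)$. By equicontinuity, the moments above converge uniformly along Cauchy sequences of velocities.

\emph{Pointwise tails.} The function $\mathsf N=\int M\hat\psi^2dq$ satisfies
\[
\partial_t\mathsf N+2\dv(u\mathsf N)-\varepsilon_0\Delta\mathsf N\le C_u\mathsf N
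\]
in the sense of distributions, so $\mathsf N\le C_u\|\hat\psi_0\|_\infty^2$. Since $\int M(U_i')^2dq<\infty$, this gives the pointwise bound on $\tau[u]$. It also shows that, for fixed $u$, the integrals defining $\tau[u]$ are uniform limits of the integrals cut off near $\partial D$. Thus $\tau[u]$ is continuous. Cutting off can only decrease $\tau[u_n]$, and so (T2) follows.

\emph{Integrated tails.} To obtain (T1), it remains to show that $\iint_{\{d_i<\delta\}}\psi/d_i\to0$ as $\delta\to0$, uniformly in $t$ and $u$. Let $P_s$ be the Markov semigroup on $L^2_M(D)$ generated by the last term of \eqref{FP}.

The measure $M\,dq$ is doubling. Its density is comparable to a power of a concave function on a convex set, so it satisfies the scale-invariant Poincar\'e inequality on balls \cite{ChW}. Under these two conditions, Sturm's theorem \cite{St} bounds the kernel of $P_s$ with respect to $M\,dq'$, for $s\le1$, by
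\[
C\,V(q',\sqrt s)^{-1}e^{-|q-q'|^2/(Cs)} ,
\]
where $V(q',\varsigma)\asymp\varsigma^{3K}\prod_j(d_j(q')+\varsigma)^{\theta_j}$ is the measure of a ball. For $O=\{d_i<\delta\}$ and $\delta^2\le s\le1$, it follows that $P_s1_O\le C(\delta/\sqrt s)^{\theta_i+1}$.

The marginal $h=\int\hat\psi\,dx$ solves the equation of $P_s$ with an additional flux $J$, and
\[
\int\frac{|J|^2}{Mh}\,dq\le C\int|\nabla u|^2\varrho\,dx\le C .
\]
Put $v(t')=P_{t-t'}1_O$ and $w=v-v^2/2$. Then
\[
\frac d{dt'}\int Mhw\,dq\le\int J\cdot\nabla w\,dq-c\int Mh|\nabla v|^2dq\le C .
\]
To justify this, replace $h$ by the bounded function $P_\eta h$ and apply Fatou's lemma. Integrating over $(t-s,t)$ gives
\[
\int_OMh(t)\,dq\le C(\delta/\sqrt s)^{\theta_i+1}+Cs .
\]
If $t<s$, integrate from $0$ instead and use the symmetry of $P_t$ and the boundedness of $\hat\psi_0$; the same bound results. The choice $s=\delta^{2(\theta_i+1)/(\theta_i+3)}$ bounds the mass in $O$ by $C\delta^{1+(\theta_i-1)/(\theta_i+3)}$. Summing over dyadic values of $\delta$ completes the proof.
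\end{proof}

\begin{theorem}\label{polthm}
Let the assumptions of Theorem \ref{main} hold, and let $\delta>0$. There is a constant $C$, independent of $\hat\psi_0$, with the following property. For every nonnegative $\hat\psi_0\in C(\T^3\times\overline D)$, the system \eqref{P}, with $\cT-\tau$ in place of $\cT$, coupled to \eqref{FP} has a weak solution with data $(\rho_0,u_0,M\hat\psi_0)$. It satisfies $\psi\in C([0,T];L^1)$ and, for all $t$,
\[
E(t)+\mathcal F(t)+\int_0^t(\cD+\cD_\psi)\le E(0)+\mathcal F(0)+\delta+C\big(\|\hat\psi_0\|_\infty+\|\hat\psi_0\|_\infty^2\big).
\]
Equation \eqref{FP} holds against all test functions that are $C^1$ up to the boundary.
\end{theorem}

\begin{proof}
Take $(\bar\rho,\bar u,R)$ from Theorem \ref{subsol}, with $\delta/3$ in place of $\delta$. By Lemma \ref{pol}, the field
\[
\bar R=R+\tau[\bar u]+\Big(\frac\delta3+C_{\bar u}\big(\|\hat\psi_0\|_\infty+\|\hat\psi_0\|_\infty^2\big)\Big)I
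\]
makes $(\bar\rho,\bar u)$ a subsolution. Apply Proposition \ref{iter} with $\vartheta=1$.

Along the iteration, $\psi[u^n]$ converges in $C([0,T];L^1)$, $\varrho$ stays bounded, and $\nabla u^n$ converges strongly in $L^2$. The drift terms in \eqref{FP} therefore converge. In the diffusion terms $2M\sqrt{\hat\psi}\,\nabla\sqrt{\hat\psi}$, one factor converges strongly in $L^2_M$ and the other weakly. By lower semicontinuity, \eqref{free} holds in the limit as an inequality. Adding it to \eqref{profile} gives the result.
\end{proof}

\section{Conclusions}

We have constructed global weak solutions of the three-dimensional compressible Navier--Stokes equations for large smooth data when $1\le\gamma<\frac{17}{16}$, and in particular for an isothermal gas. Their energy law differs from the classical one by an arbitrarily small, prescribed amount, and is exact for a dense set of data. The regularization result behind the construction, Theorem \ref{subsol}, holds for every $\gamma\ge1$. The bound on $\gamma$ comes from two competing requirements on the distance $\ell$ in Section \ref{sec:par}. The stress that confines a particle is small only if $\ell\ll r^{2(\gamma-1)}$, whereas the reaction of the surrounding fluid is small only if $\ell\gg r^{1/8}$.

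We have not proved the exact energy inequality from prescribed data, nor treated vacuum, rough data or solid walls. For the polymer model, the error in the energy inequality is small only at low polymer concentration. Removing that restriction would require a version of Theorem \ref{subsol} for the coupled system.

\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi and N. Fusco, An approximation lemma for $W^{1,p}$ functions, in \emph{Material Instabilities in Continuum Mechanics}, Oxford University Press, 1988, 1--5.
\bibitem{BS} J. W. Barrett and E. S\"uli, Existence of global weak solutions to compressible isentropic finitely extensible nonlinear bead-spring chain models for dilute polymers, arXiv:1407.3763.
\bibitem{BCK} E. Bru\`e, M. Colombo and A. Kumar, Flexibility of two-dimensional Euler flows with integrable vorticity, arXiv:2408.07934.
\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019), 101--144.
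\bibitem{CW} F. Cavalletti and M. Westdickenberg, The polar cone of the set of monotone maps, \emph{Proc. Amer. Math. Soc.} 143 (2015), 781--787.
\bibitem{ChW} S.-K. Chua and R. L. Wheeden, Estimates of best constants for weighted Poincar\'e inequalities on convex domains, \emph{Proc. London Math. Soc.} 93 (2006), 197--226.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.
\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.
\bibitem{Ge} F. W. Gehring, The $L^p$-integrability of the partial derivatives of a quasiconformal mapping, \emph{Acta Math.} 130 (1973), 265--277.
\bibitem{HPZ} G. Hong, H. Peng and C. Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.
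\bibitem{Hu} X. Hu, Hausdorff dimension of concentration for isentropic compressible Navier--Stokes equations, arXiv:1606.06825.
\bibitem{HZ} X. Huang and H. Zhou, Non-uniqueness from the rest state for the compressible Navier--Stokes equations with classical viscosity, arXiv:2612.10536.
\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, 1998.
\bibitem{LZ} Y. Liu and P. Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations, arXiv:2611.27830.
\bibitem{MN} A. Matsumura and T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, \emph{J. Math. Kyoto Univ.} 20 (1980), 67--104.
\bibitem{Mu} S. M\"uller, Higher integrability of determinants and weak convergence in $L^1$, \emph{J. Reine Angew. Math.} 412 (1990), 20--34.
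\bibitem{NS} A. Novotn\'y and I. Stra\v skraba, \emph{Introduction to the Mathematical Theory of Compressible Flow}, Oxford University Press, 2004.
\bibitem{PW} P. I. Plotnikov and W. Weigant, Isothermal Navier--Stokes equations and Radon transform, \emph{SIAM J. Math. Anal.} 47 (2015), 626--653.
\bibitem{St} K.-T. Sturm, Analysis on local Dirichlet spaces III: The parabolic Harnack inequality, \emph{J. Math. Pures Appl.} 75 (1996), 273--297.
\bibitem{TS} R. Temam and G. Strang, Functions of bounded deformation, \emph{Arch. Ration. Mech. Anal.} 75 (1980), 7--21.
\bibitem{Yu} C. Yu, Endpoint compactness and finite-energy weak solutions for the 2D isothermal compressible Navier--Stokes, arXiv:2610.12387.
\end{thebibliography}

\end{document}
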